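\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\rmq}{\medskip\noindent\textbf{Remark: }}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
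\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kC}{\mathfrak{C}^{\lambda}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Grb}{\overline{\Gr}}
\newcommand{\pH}{{}^{p}\!H}

\begin{document}
\title{The support theorem for the Hitchin--Frenkel--Ng\^o fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{center}\textbf{Abstract:}\end{center}
We prove that the stable part of the direct image of the intersection complex under the Hitchin--Frenkel--Ng\^o fibration has full support, under an explicit ampleness condition. In particular the inductive strata, which the known support theorem allows, carry no stable summand. Stable orbital integrals of the Satake basis of the spherical Hecke algebra are therefore obtained by intermediate extension from the cohomology of Prym varieties.

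\medskip
\begin{center}\textbf{R\'esum\'e:}\end{center}
Sous une condition d'amplitude explicite, la partie stable de l'image directe du complexe d'intersection par la fibration de Hitchin--Frenkel--Ng\^o est de support plein. En particulier, les strates inductives ne portent aucun facteur direct stable.

\section*{Introduction}

The geometric core of Ng\^o's proof of the fundamental lemma \cite{N} is a support theorem. It says that the stable cohomology of the Hitchin fibration is the intermediate extension of the cohomology of its smooth fibres. We prove the corresponding statement for groups and for the Satake basis of the spherical Hecke algebra.

Let $X$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$. In this introduction $G$ is split, semisimple and simply connected, of rank $r$, with root system $\Phi$, Weyl group $W$ and fundamental weights $\omega_i$. The characteristic $p$ of $k$ is zero or greater than twice the Coxeter number of every simple factor.

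Let $\la=\sum\la_x[x]$ be a divisor on $X$ whose coefficients are dominant coweights. The stack $\cM_\la$ of Frenkel--Ng\^o \cite{FN} and Bouthier \cite{Bo1} classifies $G$-torsors with a meromorphic automorphism whose poles are bounded by $\la$. Traces in the fundamental representations define the fibration
\[
f:\cM_\la\longrightarrow\cA_\la=\bigoplus_{i=1}^rH^0\bigl(X,\co_X(\langle\omega_i,-w_0\la\rangle)\bigr).
\]
Over the anisotropic locus, $f$ is proper with fibres of some dimension $n$, and a Picard stack $\cP$ acts on it. The \emph{stable part} of $\pH^i(f_*IC_{\cM_\la})$ is the largest direct summand on which $\pi_0(\cP)$ acts trivially. Bouthier's transversality theorem \cite{Bo1} identifies $IC_{\cM_\la}$, over a suitable open set, with the pull-back of the intersection complex of a product of affine Schubert varieties. Over a finite field, the Frobenius traces on the stable part are then the stable orbital integrals of the Satake basis element $\phi_\la$.

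Ng\^o's method detects supports in the top cohomology of the fibres. For Lie algebras the stable top cohomology has rank one, and full support follows. For groups this last step fails. Each $\mu<\la$ gives an \emph{inductive stratum} $\cA_\mu\subset\cA_\la$. For $\mu$ large, its codimension is exactly the one that Ng\^o's inequality permits, and along it the number of irreducible components of the fibre modulo $\cP$ jumps to a weight multiplicity of the dual group (Chi \cite{Ch1}).

A support theorem of the same shape as Ng\^o's is stated in Bouthier's preprint \cite{Bo2}. That work uses the density of the regular locus in the fibres, which was later found to fail \cite{Ch1}. Wang \cite[\S1.4]{W2} proved a support theorem that allows the inductive strata, and used it to prove the spherical fundamental lemma. In \cite{W1} he points to a potential new phenomenon not explained by endoscopy. To our knowledge it has remained open whether these strata are supports. We show that they are not.

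\medskip
A generically regular semisimple point $a\in\cA_\la$ defines a torus over the function field of $X$. Let $\kt_a$ be the Lie algebra of its N\'eron model, a vector bundle on $X$. Let $\eps(a)$ be the least degree of a line bundle $L$ with $H^0(\kt_a\otimes L)\neq0$. Put $w(a)=0$ if $p=0$, and $w(a)=\sum_x\lfloor d_x(a)/p\rfloor$ otherwise, where $d_x(a)$ is the order of the discriminant at $x$. We call $a$ \emph{ample} if
\[
\eps(a)>2g+2w(a).
\]
Let $\mathbb V$ be the local system, on a dense open subset of $\cA_\la$, given by the $H^1$ of the Prym varieties.

\begin{thm}\label{intro1}
There is an open subset $U$ of the anisotropic locus, containing every ample point, over which
\[
\pH^i(f_*IC_{\cM_\la})_{st}\simeq IC\bigl(U,\textstyle\bigwedge^{n+i}\mathbb V\bigr)\qquad\text{for all }i.
\]
\end{thm}

Over a finite field the isomorphism commutes with Frobenius, up to the normalizing Tate twist, because it is determined at the generic point. So the stable orbital integrals of $\phi_\la$ are determined by the monodromy of a family of abelian varieties. The extra components over $\cA_\mu$ are all accounted for by higher stalks of these intermediate extensions.

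A point is ample once $\la$ is large compared with the non-reduced part of its discriminant. This is the range used in local applications. In characteristic zero, ampleness places no bound on the singularities: it holds on the whole anisotropic locus if $X=\mathbb P^1$, and in any genus if the monodromy is irreducible and there are more than $2g|\Phi|$ branch points (Proposition \ref{size}).

We prove the theorem for split reductive groups with simply connected derived group, and then for their quasi-split forms. We also treat the setting of Frenkel and Ng\^o, where the poles move.

\begin{thm}\label{intro2}
Let $k=\overline{\mathbb F}_p$ and let $V$ be an irreducible representation of the dual group. Let $\cK_{d,V}$ be the restriction to the diagonal of the $d$-th Frenkel--Ng\^o kernel attached to $V$. Over an open set containing every ample point, its direct image on the Hitchin base is semisimple, and the stable part has full support.
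\end{thm}

The proof never counts irreducible components. A proper stable support produces a stable class of top degree $2n$ on a fibre that carries an action of $\Gm$ with a single $\cP$-orbit of fixed points. We show that this class must lift to equivariant cohomology. On the other hand, the stable equivariant cohomology is generated, up to torsion, by classes coming from the abelian part of $\cP$ and from the Schubert variety. The strict support condition on the intersection complex puts these generators in degrees less than $2n$, and this gives a contradiction.

Several ingredients are borrowed. The upper bound on the codimension of a support, and the polarization behind it, are due to Ng\^o \cite{N}; see \cite{MS,W2} for singular total spaces. We reprove the bound in the form we need. Supports are detected by the intersection forms of de Cataldo--Migliorini \cite{dCM}. Torus localization on affine Springer fibres goes back to Goresky--Kottwitz--MacPherson \cite{GKM}. Proposition \ref{model} is a variant of the local models of \cite{Bo1,Ch2,W2}, and the codimension estimate is in the spirit of Arbarello--Cornalba \cite{AC}. We make no claim about non-ample points, and we do not compute the non-stable parts.

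\medskip
Section 1 recalls the fibration and its symmetries. Section 2 states the main theorem and reduces it to the vanishing of an intersection form. Section 3 proves the codimension estimate. Section 4 contains the localization argument and ends the proof. Section 5 treats quasi-split groups and moving poles. The appendix proves a known property of Schubert varieties.

\section{Recollections on the Hitchin--Frenkel--Ng\^o fibration}

\subsection{The fibration}
We keep $k$, $X$ and the hypothesis on $p$, so that $p\nmid|W|$. Cohomology has coefficients in $\Ql$, and Tate twists are omitted. We write $F$ for the function field, and $\co_x\subset F_x$ for the completions at $x$.

From now on $G$ is split reductive, with simply connected derived group $G_0$ of rank $r>0$. Let $T$ be a maximal torus, $T_0=T\cap G_0$ and $\kt=\Lie T_0$. The Killing form identifies $\kt$ and $\Lie G_0$ with their duals. Lift the fundamental weights to characters $\omega_i$ of $T$, and let $\chi_i$ be the characters of the corresponding representations. The map $\det:G\to G/G_0$ and the $\chi_i$ identify $T/W$ with $G/G_0\times\mathbb A^r$ \cite{St}.

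Fix $\la=\sum\la_x[x]$ with non-empty support $S$, and fix $\phi_0\in(G/G_0)(F)$ with divisor $\det\la$. Write $\langle\rho,\la\rangle=\sum_x\langle\rho,\la_x\rangle$. Let $\Grb_\la=\prod_{x\in S}\Grb_{\la_x}$ be the product of the reduced Schubert varieties, of dimension $\langle2\rho,\la\rangle$. Let $\cS$ be its intersection complex, shifted so as to be $\Ql$ on the open orbit. Then
\begin{equation}\label{strict}
\cS|_{\Gr_\mu}\text{ lies in degrees }<\langle2\rho,\la-\mu\rangle\qquad(\mu<\la).
\end{equation}

The stack $\cM=\cM_\la$ classifies pairs $(E,\phi)$. Here $E$ is a $G_0$-torsor on $X$, and $\phi$ is a section of the adjoint bundle $E\times^{G_0}G$ over $X-S$, with $\det\phi=\phi_0$ and with relative position in $\Grb_\la$. The $\chi_i(\phi)$ define
\[
f:\cM\to\cA=H^0(X,\kC),\qquad\kC=\bigoplus_{i=1}^r\co_X(\langle\omega_i,-w_0\la\rangle).
\]
The bundle $\kC$ has degree $\langle\rho,\la\rangle$. We write $\cM_a$ for the fibre over $a$, and put
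\[
n=n_\la=\langle\rho,\la\rangle+r(g-1).
\]

Choose an effective divisor $N$ with support $S$, so large that $\prod_{x\in S}G_0(\co_x)$ acts on $\Grb_\la$ through $G_N=G_0(\co_N)$. The relative position defines a map
\[
\ev:\cM\to\cY=[G_N\backslash\Grb_\la],
\]
and we put $\cF=\ev^*\cS$.

\subsection{The cameral curve}
Let $a$ be a point of $\cA$ with values in an algebraically closed field $k'$. We extend scalars to $k'$ without changing notation. The discriminant $\prod_{\alpha\in\Phi}(1-\alpha)$, evaluated at $a$, is a section of $\co_X(\sum\langle2\rho,\la_x\rangle[x])$. Assume it is non-zero, and let $d_x(a)$ be its order at $x$.

Pull back $T\to T/W$ by $a$, and let $\pi:Y\to X$ be the smooth projective model of one component. This is a tame Galois cover with group $W_a\subset W$. It carries an equivariant rational map $\gamma:Y\dashrightarrow T$, regular away from $S$. Let $T_a$ be the torus over $F$ obtained by twisting $T_0$ by $Y$. Its N\'eron model is $J^\flat=(\pi_*T_0)^{W_a}$, with Lie algebra
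\[
\kt_a=(\pi_*\co_Y\otimes\kt)^{W_a}.
\]
Since $\kt\to\kt/W$ is finite, a rational section of $\kt_a\otimes L$ is regular exactly when all its $W$-invariant polynomials are regular. The point $a$ is \emph{anisotropic} if $H^0(\kt_a)=0$. In that case $H^0(J^\flat)=T_0^{W_a}$ is finite and killed by $|W|$.

The dual $\kn_a$ of $\kt_a$ is the sheaf of equivariant rational maps $Y\dashrightarrow\kt$ whose pole at each point has order less than the ramification index. Let $c_x$ be the codimension in $\kt$ of the invariants of an inertia group at $x$, and put $c=\sum c_x$. Then $\kn_a/\kt_a$ has length $c_x$ at $x$ and is killed by the maximal ideal. Hence $\deg\kn_a=-\deg\kt_a=c/2$. We put
\[
b=r(g-1)+c/2,\qquad\delta(a)=n-b=\langle\rho,\la\rangle-c/2.
\]
If $a$ is anisotropic, then $b=\dim H^1(\kt_a)$.

The differentials $d\chi_i(\gamma)$ are equivariant and generically independent, and their poles are bounded by $\langle\omega_i,-w_0\la\rangle$. Comparing degrees, they give an injection
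\begin{equation}\label{colength}
(\kC)^\vee\hookrightarrow\kt_a\quad\text{of colength }\delta(a).
\end{equation}
In particular $\delta(a)\geq0$.

\subsection{The Picard stack}
Up to nilpotents, $\cM$ is the stack of sections of the twisted Vinberg monoid modulo $G_0$, with fixed abelianization. We use the following results from \cite{Bo1} and \cite[\S\S2, 4]{Ch2}; see also \cite{W2}. Part (iii) combines the dimension formula for Kottwitz--Viehmann varieties with the product formula.

\begin{thm}\label{known}
\begin{enumerate}
\item[(i)] For every $a\in\cA(R)$ there is a smooth commutative group scheme $J_a$ on $X_R$. For every $(E,\phi)$ above $a$ there is a functorial homomorphism $J_a\to\underline{\mathrm{Aut}}(E,\phi)$, which is an isomorphism away from $S$ and the discriminant. Thus the stack $\cP$ of $J_a$-torsors acts on $\cM$.
\item[(ii)] The anisotropic locus $\cA^{ani}$ is open. Over it, $\cM$ and $\cP$ are Deligne--Mumford stacks of finite type, $f$ is proper and $\cP$ is smooth.
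\item[(iii)] The fibres of $f$ over $\cA^{ani}$ are non-empty of dimension $n_\la$.
\end{enumerate}
\end{thm}

From now on we work over $\cA^{ani}$. Torsors under connected reductive groups over $F$ are trivial. So if $\gamma_0\in G(F)$ lies in the class $a$, then
\begin{equation}\label{adelic}
\cM_a(k')=T_a(F)\backslash\{(g_x)\in G_0(\mathbb A)/G_0(\co_{\mathbb A})\mid g_x^{-1}\gamma_0g_x\in\Grb_{\la_x}\text{ for all }x\}.
\end{equation}
The group $T_a(\mathbb A)$ surjects onto the points of $\cP_a$ and acts by left multiplication.

Let $\cP_N$ classify $J_a$-torsors trivialized along $N$. An automorphism of such an object is killed by $|W|$ and lies in a pro-unipotent group, so it is trivial. Hence $\cP_N$ is a smooth commutative group algebraic space of finite type, which surjects onto $\cP$.

A trivialization along $N$ extends to the formal neighbourhood of $S$. Two extensions differ by an automorphism that acts trivially on $\Grb_\la$. It follows that $\ev$ factors through $[\cM/\cP_N]$, and so $\cF$ descends to this quotient.

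If $\cG$ is a complex on $[\cM_a/\cP_{N,a}]$, the finite group $\pi_0(\cP_{N,a})$ acts on $H^*(\cM_a,\cG)$. We denote the invariants by $H^*(\cM_a,\cG)^{st}$ and call them stable. Where $\cF$ is the shifted intersection complex, $\cP_N$ acts on it through the canonical action of $\cP$. So this agrees with the notion of stable part in \cite[\S6.2]{N}.

\section{Statement of the main theorem}

\subsection{Ample points}
\begin{defi}
Let $a$ be a geometric point of $\cA$ with non-zero discriminant. Define $\eps(a)$ and $w(a)$ as in the introduction. We say that $a$ is ample if $\eps(a)>2g+2w(a)$, that is, if $H^0(\kt_a\otimes L)=0$ for every line bundle $L$ of degree at most $2g+2w(a)$.
\end{defi}

An ample point is anisotropic. If one exists, then \eqref{colength} and Serre duality give $H^1(\kC)=0$, so
\begin{equation}\label{dimA}
\dim\cA=\langle\rho,\la\rangle+r(1-g).
\end{equation}

\begin{prop}\label{size}
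\begin{enumerate}
\item[(i)] $\eps(a)\geq\min_i\deg\langle\omega_i,-w_0\la\rangle-\delta(a)$.
\item[(ii)] If $W_a$ acts irreducibly on $\kt$, then $\pi$ has at most $|\Phi|\,\eps(a)$ branch points.
\item[(iii)] If $g=0$ and $w(a)=0$, then $a$ is ample if and only if it is anisotropic.
\item[(iv)] Every generization of an ample point is ample.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s:L^{-1}\to\kt_a$ be non-zero, with $\deg L=\eps(a)$.

(i) By \eqref{colength}, the preimage of $(\kC)^\vee$ has degree at least $-\eps(a)-\delta(a)$. It maps non-trivially to one of the summands of $(\kC)^\vee$.

(ii) The values of $s$ on $Y$ span a non-zero $W_a$-stable subspace, hence span $\kt$. So $\prod_{\alpha\in\Phi}\alpha(s)$ is a non-zero section of $L^{|\Phi|}$. At a branch point the value of $s$ is fixed by the inertia group, so it lies on a root hyperplane and this section vanishes.

(iii) On $\mathbb P^1$, every line bundle of degree $\leq0$ embeds in $\co$.

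(iv) Let $R$ be a discrete valuation ring, and take an $R$-point of $\cA$ with generic point $a'$ and ample special point $a$. Zeros of the discriminant can only merge under specialization, so $w(a')\leq w(a)$.

Let $s'$ be a non-zero section of $\kt_{a'}\otimes L'$ with $\deg L'=\eps(a')$. After enlarging $R$, we may assume that $s'$ is defined over its fraction field and that $L'$ extends to $X_R$. The torus $T_{a'}$ extends over the generic point of the special fibre. Scale $s'$ so that it is regular and non-zero at that point. Its invariant polynomials are then regular in codimension one, hence on all of $X_R$. So $s'$ reduces to a non-zero section of $\kt_a\otimes L'$, and $\eps(a)\leq\eps(a')$.
\end{proof}

\subsection{The local model}
\begin{prop}\label{model}
If $a$ is ample, then $\ev$ is smooth at every point of $\cM_a$, and $\cM$ has dimension $\langle2\rho,\la\rangle$ there.
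\end{prop}

\begin{proof}
The stack $\cM\times_\cY\Grb_\la$ classifies tuples $(E,\tau,h,\phi)$. Here $\tau$ trivializes $E|_N$, the point $h$ lies in $\Grb_\la$, and $\phi$ is an isomorphism from $E$ to its modification $E^h$. The latter is a $G_0$-torsor, since $\phi_0$ trivializes its determinant.

We check the lifting criterion over $\Grb_\la$ for a small extension of Artinian local rings. The lift of $h$ is given. Lift $(E,\tau)$ arbitrarily. The obstruction to lifting $\phi$ is the difference in $H^1(X,\ad E)$ between the two deformations $E$ and $E^h$.

Choose $y\notin S$. Regluing $E$ at $y$ by an element $\zeta\in\ad E\otimes F_y$ leaves $\tau$ intact. Up to sign, it changes the obstruction by the class of $\zeta-\Ad(\phi)\zeta$. By Serre duality these classes span $H^1(X,\ad E)$, unless some non-zero $s\in H^0(\ad E\otimes\Omega^1_X)$ is fixed by $\Ad(\phi)$. Such an $s$ lies generically in $\Lie T_a\otimes\Omega^1_X$ and has regular invariant polynomials. It is therefore a section of $\kt_a\otimes\Omega^1_X$, and it vanishes by ampleness. This proves smoothness.

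The Euler characteristic of the relative tangent complex is $\chi(\ad E)-\chi(\ad E(-N))=\dim G_N$. This gives the dimension.
\end{proof}

Assume that ample points exist. Let $U_0\subset\cA^{ani}$ be the complement of the image of the non-smooth locus of $\ev$. It is open because $f$ is proper, and it contains all ample points. Over $U_0$ we have $\dim\cM=\dim\cA+n$ by \eqref{dimA}, and
\[
IC_\cM=\cF[\dim\cA+n].
\]
The decomposition theorem \cite{BBD}, applied on the coarse moduli space, shows that $\cK=f_*\cF$ is semisimple over $U_0$.

\subsection{The support theorem}
Let $\mathbb V$ be the local system on a dense open subset of $\cA$ whose geometric generic fibre is the $H^1$ of the maximal abelian quotient of $\cP^0_{N,a}$. This quotient is the Prym variety, up to isogeny. The following statement contains Theorem \ref{intro1}.

\begin{thm}\label{main}
There is an open subset $U\subset U_0$, containing every ample point, over which $\pH^i(f_*IC_\cM)_{st}\simeq IC(U,\bigwedge^{n+i}\mathbb V)$ for all $i$.
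\end{thm}

Let $Z\subset U_0$ be closed and irreducible, with geometric generic point $a$, and let $i:f^{-1}(Z)\to\cM$ be the inclusion. By smooth base change, the morphism $i^!\cF\to i^*\cF$ descends to the quotient by $\cP_N$. It induces
\[
\beta_Z:H^*(\cM_a,i^!\cF)^{st}\longrightarrow H^*(\cM_a,\cF)^{st}.
\]

\begin{prop}\label{key}
Suppose that $a$ is ample.
\begin{enumerate}
\item[(i)] If $Z\neq U_0$, then $\beta_Z=0$.
\item[(ii)] If $Z=U_0$, then $H^*(\cM_a,\cF)^{st}$ is canonically isomorphic to $\bigwedge^*\mathbb V_a$.
\end{enumerate}
\end{prop}

This is proved in Section \ref{end}.

\begin{lem}
Proposition \ref{key} implies Theorem \ref{main}.
\end{lem}

\begin{proof}
By proper base change, $\beta_Z$ is the stable part of the map from the costalk of $\cK$ along $Z$ to its stalk, taken at $a$. On a simple summand with support $Z$ this map is an isomorphism. On a simple summand with strictly larger support it is zero in cohomology, because costalk and stalk lie in disjoint ranges of degrees. Its image is thus identified with the stalk at $a$ of the part of $\bigoplus_j\pH^j(\cK)$ with support $Z$. This identification commutes with the action of local sections of $\cP_N$.

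Consequently $\beta_Z\neq0$ whenever $Z$ supports a simple stable summand. If moreover $Z\neq U_0$, then $a$ is not ample by (i), so $Z$ contains no ample point by Proposition \ref{size}(iv). Remove these finitely many subsets from $U_0$ to obtain $U$.

Over $U$ the stable part is the intermediate extension of its generic restriction. The generic point of $U$ is ample, so (ii) computes that restriction.
\end{proof}

We record the degree bounds used below.

\begin{lem}\label{degrees}
Let $m=\codim Z$. Then $H^j(\cM_a,\cF)=0$ for $j>2n$, and $H^j(\cM_a,i^!\cF)=0$ for $j<2m$.
\end{lem}

\begin{proof}
By Theorem \ref{known}(iii) applied to $\mu$, the locus in $\cM_a$ of relative position $\mu$ has dimension at most $n_\mu=n-\langle\rho,\la-\mu\rangle$. On this locus $\cF$ lies in degrees $\leq\langle2\rho,\la-\mu\rangle$. This gives the first bound. Since $\cK[\dim\cA+n]$ is self-dual, $H^j(\cM_a,i^!\cF)$ is dual to $H^{2n+2m-j}(\cM_a,\cF)$. This gives the second.
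\end{proof}

\section{The codimension lemma}

A branch point $x$ of $\pi:Y\to X$ is called \emph{ordinary} if $x\notin S$ and $d_x(a)=1$.

\begin{prop}[Codimension lemma]\label{codim}
Let $Z\subset U_0$ be closed and irreducible, with ample geometric generic point $a$. Then $\codim Z\geq\delta(a)$. If equality holds, every branch point is ordinary.
\end{prop}

Ampleness gives $H^1(\kn_a)=0$. By Riemann--Roch and \eqref{dimA},
\begin{equation}\label{hn}
h^0(\kn_a)=r(1-g)+c/2=\dim\cA-\delta(a).
\end{equation}
We compare $\dim Z$ with this number by differentiating $\gamma$.

\subsection{Derivations}
Let $\Sigma_w$ be the set of branch points that are inseparable over $k(Z)$. It is empty if $p=0$. Its points lie outside $S$ and satisfy $p\mid d_x(a)$, because the discriminant is defined over $k(Z)$. So they are not ordinary, and $|\Sigma_w|\leq w(a)$.

Choose $t\in k(X)$ that is regular and \'etale at all the branch points. Let $k_1$ be the separable closure of $k(Z)(t(x):x\in\Sigma_w)$. All branch points are rational over $k_1$. Since the cover is tame, $Y$ descends to a smooth curve over $k_1$, and $\kt_a$ and $\kn_a$ descend with it. We work over $k_1$.

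The $k$-derivations of $k_1$ form a $k_1$-vector space of dimension $\dim Z$. Let $\cD$ be the subspace of those that kill $t(x)$ for all $x\in\Sigma_w$. Then
\begin{equation}\label{dimD}
\dim\cD\geq\dim Z-|\Sigma_w|.
\end{equation}
Extend $\partial\in\cD$ to $k_1(X)$ so that it kills $k(X)$, and then uniquely to $k_1(Y)$. Put
\[
v_\partial=\partial\gamma/\gamma.
\]
This is an equivariant rational map on $Y$. It takes values in $\kt$, because $\det\gamma=\phi_0$ is defined over $k$. If $v_\partial=0$, then $\partial$ kills every $\chi_i(\gamma)$, hence kills $k(Z)$, hence is zero. So $\partial\mapsto v_\partial$ is $k_1$-linear and injective.

\subsection{Local conditions}
For a branch point $x$, put $u=t-t(x)$. Write $\kt_x\subset\kn_x$ for the completed stalks of $\kt_a\subset\kn_a$.

\begin{lem}\label{local}
We have $v_\partial\in H^0(\kn_a)$ for all $\partial\in\cD$. If $x$ is a non-ordinary branch point, there is a $k_1$-subspace $\km_x\subset\kn_x$ that contains $u^2\kn_x$ and all the $v_\partial$. It has codimension at least $1$, and at least $2$ if $x\in\Sigma_w$.
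\end{lem}

\begin{proof}
Away from $S$ and the branch points, $\partial$ preserves the local rings of $Y$ and $\gamma$ is regular. So $v_\partial$ is regular there.

Let $x\in S$. There is a uniformizer $u$ defined over $k$, so $\partial u=0$. Locally $\gamma=(u^{1/e})^\nu\gamma_1$, where $e$ is the ramification index, $\nu$ is a coweight and $\gamma_1$ is regular. Hence $v_\partial\in\kt_x$. If $x$ is a branch point we take $\km_x=\kt_x$, which has codimension $c_x\geq1$.

Now let $x\notin S$ be a branch point, so that $\gamma\in T(k_1[[u^{1/e}]])$. On this ring $\partial=\partial^c-\partial(t(x))\,d/du$, where $\partial^c$ acts on coefficients. Projecting logarithmic derivatives to $\kt$ along the centre, we get
\begin{equation}\label{split}
v_\partial=\partial^c\log\gamma-\partial(t(x))\,\frac{d\log\gamma}{du},\qquad\partial^c\log\gamma\in\kt_x,\quad\frac{d\log\gamma}{du}\in\kn_x.
\end{equation}
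This proves the first assertion.

Suppose that $x$ is not ordinary. We claim that all the $\partial^c\log\gamma$ lie in a subspace $\km'_x$ with $u\kt_x\subset\km'_x\subset\kt_x$, of codimension at least $2$ in $\kn_x$. If $c_x\geq2$, take $\km'_x=\kt_x$.

If $c_x=1$, the inertia group is generated by a reflection $s_\alpha$, and $e=2$. Write
\[
\gamma=\gamma(0)\,(1+\theta\,\check\alpha\,u^{1/2}+\cdots),\qquad\theta\in k_1.
\]
The element $\gamma(0)$ is fixed by $s_\alpha$. Since $G_0$ is simply connected, $\check\alpha$ is injective, and so $\alpha(\gamma(0))=1$. Now $d_x(a)=\sum_{\beta\in\Phi}\val(1-\beta(\gamma))$ is greater than $1$. This leaves two cases.
\begin{itemize}
\item $\theta=0$. Then $\partial^c\log\gamma$ has no term in $u^{1/2}$.
\item $\beta(\gamma(0))=1$ for some root $\beta\neq\pm\alpha$. Then $\beta$ kills the constant term of $\partial^c\log\gamma$. The constant terms of elements of $\kt_x$ fill out $\ker\alpha$, on which $\beta$ is non-zero.
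\end{itemize}
In each case we have a non-trivial linear condition on $\kt_x/u\kt_x$ that does not depend on $\partial$. This proves the claim.

By \eqref{split}, we may take $\km_x=\km'_x$ if $x\in\Sigma_w$, and $\km_x=\km'_x+k_1\,d\log\gamma/du$ otherwise. Both contain $u\kt_x\supset u^2\kn_x$.
\end{proof}

\subsection{Proof of the codimension lemma}
Let $\Sigma'$ be a set of at most $w(a)+1$ points. The line bundle $\Omega^1_X(2\Sigma')$ has degree at most $2g+2w(a)$, so ampleness gives $H^1(\kn_a(-2\Sigma'))=0$. Therefore
\[
H^0(\kn_a)\longrightarrow\bigoplus_{x\in\Sigma'}\kn_x/u^2\kn_x
\]
is surjective. We combine this with \eqref{dimD} and Lemma \ref{local}.
\begin{itemize}
\item If $\Sigma_w\neq\emptyset$, take $\Sigma'=\Sigma_w$. Then $\dim Z-|\Sigma_w|\leq h^0(\kn_a)-2|\Sigma_w|$, so $\dim Z<h^0(\kn_a)$.
\item If $\Sigma_w=\emptyset$ and some branch point $x$ is not ordinary, take $\Sigma'=\{x\}$. Again $\dim Z<h^0(\kn_a)$.
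\item If all branch points are ordinary, then $\dim Z\leq h^0(\kn_a)$.
\end{itemize}
Proposition \ref{codim} now follows from \eqref{hn}.\qed

\section{The localization lemma}

In this section $a$ is an anisotropic geometric point. We write $P=\cP_{N,a}$, and $P^0$ for its neutral component.

\subsection{The abelian part}
Let $\cG$ be a complex on $[\cM_a/P]$. The action gives a map
\[
H^*(\cM_a,\cG)\to H^*(P^0)\otimes H^*(\cM_a,\cG).
\]
Contracting with $v\in H_1(P^0)$ defines an operator $\iota_v$ of degree $-1$. It is natural in $\cG$, commutes with $\pi_0(P)$, and satisfies the Leibniz rule for cup product with $H^*(\cM_a)$.

\begin{lem}\label{abelian}
The group $P^0$ is an extension of an abelian variety $B$ of dimension $b$ by an affine group. There are $v_1,\dots,v_{2b}\in H_1(P^0)$ and $\eta_1,\dots,\eta_{2b}\in H^1(\cM_a)^{st}$ with $\iota_{v_i}\eta_j=\delta_{ij}$.
\end{lem}

\begin{proof}
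We follow \cite[\S\S4.8, 4.12]{N}. The homomorphism $J_a\to J^\flat$ is generically an isomorphism. So $P\to\Bun_{J^\flat}$ is surjective with affine kernel, and its target has dimension $h^1(\kt_a)=b$. The pull-back $\Bun_{J^\flat}\to\Bun_{T_0}(Y)$ has finite kernel, since its composite with the norm is multiplication by $|W_a|$. Each root $\alpha$ gives a homomorphism $\alpha:P^0\to\Jac(Y)$. Thus the image $B$ of $P^0$ in $\Jac(Y)^\Phi$ has dimension $b$, and the kernel is affine.

Let $\ell\in H^2(\cM_a)$ be the first Chern class of $\det R\Gamma(Y,\pi^*\ad E)^{-1}$. We compute its pull-back along the orbit map $P^0\to\cM_a$ through any point $(E,\phi)$.

At the generic point of $Y$, the bundle $\pi^*\ad E$ is the sum of $\kt$ and of the root lines. Order these summands and saturate the resulting flag. The group scheme $\pi^*J_a$ preserves the flag. It acts on the graded pieces trivially or through the roots, since it does so generically. Twisting by the universal torsor over $P^0$ therefore tensors the piece of weight $\alpha$ by a family of line bundles of degree zero. This family is trivialized at a point above $N$, so it is the pull-back by $\alpha$ of the normalized Poincar\'e bundle.

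It follows that $\ell$ pulls back to $\psi=\sum_\alpha\alpha^*\Theta$, where $\Theta$ is the theta class of $\Jac(Y)$. This class does not depend on $(E,\phi)$, and it comes from an ample class on $B$. So it is an alternating form of rank $2b$ on $H_1(P^0)$.

Replace $\ell$ by its average under $\pi_0(P)$, which has the same pull-backs. Then $\iota_v\iota_{v'}\ell\in H^0(\cM_a)$ is the constant $\iota_v\iota_{v'}\psi$. Choose $v_i$ and $v'_j$ with $\iota_{v_i}\iota_{v'_j}\psi=\delta_{ij}$, and put $\eta_j=\iota_{v'_j}\ell$.
\end{proof}

If $y\in H^*(\cM_a,\cG)$ is killed by all the $\iota_v$, the Leibniz rule gives
\begin{equation}\label{clifford}
\iota_{v_{2b}}\cdots\iota_{v_1}(\eta_1\cdots\eta_{2b}\,y)=y.
\end{equation}
In the same way $\eta_1\cdots\eta_{2b}$ is non-zero on every $P^0$-orbit. So every orbit has dimension at least $b$.

\subsection{Fixed points}
\emph{Until Section \ref{end} we assume that all branch points are ordinary.}

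Let $\Sigma$ be the set of points $x$ with $x\in S$ or $d_x(a)\geq2$. The cover $Y$ is unramified at these points, so $T_a$ is split over $F_x$. For each $x\in\Sigma$, choose $h_x\in G_0(F_x)$ with $h_x^{-1}\gamma_0h_x\in T(F_x)$. Let $\xi_x$ be the conjugate by $h_x$ of the constant cocharacter $2\check\rho$. Gluing trivial $J_a$-torsors by the $\xi_x$ defines a homomorphism
\[
\xi:\Gm\to P^0.
\]
Let $O\subset\cM_a$ be the reduced closed substack of points whose isomorphism class is fixed by $\Gm$. All other points have finite stabilizer.

\begin{lem}\label{fixed}
The locus $O$ is a single $P$-orbit of dimension $b$, and it meets every connected component of $\cM_a$. Pull-back by an orbit map identifies $H^*(O)^{st}$ with $\bigwedge^*H^1(B)$. This algebra is generated by the restrictions of the $\eta_j$.
\end{lem}

\begin{proof}
Every connected component of $\cM_a$ contains a closed $P^0$-orbit. Such an orbit is proper, so it is fixed by $\Gm$.

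Let $(g_x)$ represent a point of $O$ in \eqref{adelic}. For each $s\in\Gm(k')$ there is $z\in T_a(F)$ with $\xi(s)(g_x)=z(g_x)$. This $z$ is bounded at every place, so it lies in $H^0(J^\flat)$ and is killed by $|W|$. Hence $\xi(s)^{|W|}$ fixes $(g_x)$. As $s$ is arbitrary, each $g_x$ with $x\in\Sigma$ is fixed by $\xi_x$ in the affine Grassmannian. Since $2\check\rho$ is regular, this means that
\[
g_x\in T_a(F_x)\,h_x\,G_0(\co_x).
\]
At a point $x\notin\Sigma$ we have $\la_x=0$ and $d_x(a)\leq1$. The discriminant vanishes to order at least two at non-regular elements, so $g_x^{-1}\gamma_0g_x$ has regular reduction. Elements of $G(\co_x)$ with regular reduction and equal invariants are conjugate under $G_0(\co_x)$. So here too the possible $g_x$ form one $T_a(F_x)$-orbit. This proves that $O$ is a single $P$-orbit.

Let $O^0$ be a connected component of $O$. Its coarse space is proper and homogeneous under $P^0$, so it is an abelian quotient of $P^0$. Its dimension is at most $b$ by Lemma \ref{abelian}, and at least $b$ by the remark after \eqref{clifford}. Hence $H^*(O^0)=\bigwedge^*H^1(B)$. The $\eta_j$ restrict to independent classes, so they form a basis of $H^1(O^0)$.

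Finally, $H^*(O)^{st}\to H^*(O^0)$ is injective because $\pi_0(P)$ permutes the components transitively. It is surjective because the $\eta_j$ are stable.
\end{proof}

\subsection{Equivariant classes of top degree}
Write $H^*_\xi(-)$ for the cohomology of the quotient by $\Gm$. It is a module over $H^*(B\Gm)=\Ql[u]$, with $u$ in degree $2$. Since $P$ is commutative, $\pi_0(P)$ acts on it. The Gysin sequence
\begin{equation}\label{gysin}
\cdots\to H^{j-2}_\xi\xrightarrow{\ u\ }H^j_\xi\to H^j\to H^{j-1}_\xi\xrightarrow{\ u\ }H^{j+1}_\xi\to\cdots
\end{equation}
remains exact on stable parts.

Every connected component of $\cM_a$ has a fixed point, so $u$ is injective on $H^0_\xi(\cM_a)$. By \eqref{gysin}, $H^1_\xi(\cM_a)=H^1(\cM_a)$. We may thus regard the $\eta_j$ as stable equivariant classes.

\begin{prop}[Localization lemma]\label{localization}
If $\delta(a)>0$, the map
\[
H^{2n}_\xi(\cM_a,\cF)^{st}\to H^{2n}(\cM_a,\cF)
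\]
is zero.
\end{prop}

\begin{proof}
Since $O$ is a single orbit, $\phi$ has a constant relative position $\mu\leq\la$ on it. By Lemma \ref{global} of the appendix, there are homogeneous classes $\sigma_1,\dots,\sigma_q\in H^*(\cY,\cS)$ that restrict to a basis of the stalk of $\cS$ at a point of $\Gr_\mu$.

The map $\ev$ factors through $[\cM_a/P]$. So the $\sigma_l$ pull back to stable classes in $H^*_\xi(\cM_a,\cF)$. On $O$ they define an isomorphism
\[
\bigoplus_l\Ql[-\deg\sigma_l]\simeq\cF|_O
\]
that is compatible with the action of $P$. By Lemma \ref{fixed}, $H^*(O,\cF)^{st}$ is therefore spanned by the restrictions of the classes
\[
\eta_I\sigma_l\in H^*_\xi(\cM_a,\cF)^{st},\qquad\eta_I=\prod_{j\in I}\eta_j,\quad I\subset\{1,\dots,2b\}.
\]
By \eqref{gysin} for $O$ and induction on the degree, the same classes generate $H^*_\xi(O,\cF)^{st}$ over $\Ql[u]$.

All these generators have degree less than $2n$. If $\mu=\la$, then $\deg\sigma_l=0$ and $2b=2n-2\delta(a)<2n$. If $\mu<\la$, then $b=\dim O\leq n_\mu$, and \eqref{strict} gives
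\[
\deg(\eta_I\sigma_l)<2n_\mu+\langle2\rho,\la-\mu\rangle=2n.
\]

Now let $\tilde z\in H^{2n}_\xi(\cM_a,\cF)^{st}$. Write its restriction to $O$ in terms of the generators. For degree reasons every coefficient is divisible by $u$. So there is $\tilde z'\in H^{2n-2}_\xi(\cM_a,\cF)$ such that $\tilde z-u\tilde z'$ restricts to zero on $O$.

The stack $[(\cM_a-O)/\Gm]$ is of finite type and has finite stabilizers, so $u$ is nilpotent in its cohomology. Hence $\tilde z-u\tilde z'$ is killed by a power of $u$. But $H^j(\cM_a,\cF)=0$ for $j>2n$, as in Lemma \ref{degrees}. By \eqref{gysin}, $u$ is then injective on $H^j_\xi(\cM_a,\cF)$ for all $j\geq2n$. Therefore $\tilde z=u\tilde z'$, and $\tilde z$ maps to zero in ordinary cohomology.
\end{proof}

\subsection{End of the proof}\label{end}
We now prove Proposition \ref{key}.

\begin{proof}[Proof of (i)]
Put $m=\codim Z>0$, and suppose that $\beta_Z\neq0$. Let $y$ be a non-zero element of its image, of minimal degree $j$. The image is preserved by the $\iota_v$, so they all kill $y$. By \eqref{clifford}, the stable class
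\[
z=\eta_1\cdots\eta_{2b}\,y\in H^{j+2b}(\cM_a,\cF)
\]
is non-zero. Lemma \ref{degrees} gives
\[
2m\leq j\leq2n-2b=2\delta(a),
\]
which is Ng\^o's inequality. By Proposition \ref{codim} we also have $m\geq\delta(a)$. Hence $j=2m=2\delta(a)>0$, the class $z$ has degree $2n$, and all branch points are ordinary.

Write $y=\beta_Z(y_0)$ with $y_0\in H^{2m}(\cM_a,i^!\cF)^{st}$. The cohomology of $i^!\cF$ on $\cM_a$ vanishes below degree $2m$, so
\[
H^{2m}_\xi(\cM_a,i^!\cF)=H^{2m}(\cM_a,i^!\cF).
\]
Thus $y_0$ is a stable equivariant class. The morphism $i^!\cF\to i^*\cF$ is defined on $[\cM_a/P]$, so $y$ lifts to a stable equivariant class as well. The $\eta_j$ lift too, and hence so does $z$. This contradicts Proposition \ref{localization}.
\end{proof}

\begin{proof}[Proof of (ii)]
Here Proposition \ref{codim} shows that $\delta(a)=0$ and that all branch points are ordinary. So $\dim\cM_a=n=b$. Every $P^0$-orbit has dimension at least $b$, so every orbit is closed, and hence fixed by $\Gm$. Thus $\cM_a=O$ as a space.

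The relative position $\mu$ on $O$ satisfies $n=b\leq n_\mu$. This forces $\mu=\la$, so $\cF|_{\cM_a}=\Ql$. Lemma \ref{fixed} now gives $H^*(\cM_a,\cF)^{st}\simeq\bigwedge^*H^1(B)$. On stable classes, pull-back by an orbit map does not depend on the base point. So the isomorphism is canonical, and in particular Galois equivariant.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{The quasi-split case and moving poles}

In this section $k=\overline{\mathbb F}_p$. Theorem \ref{known} is proved in \cite{W2} for quasi-split groups, and in families where the divisor varies.

\subsection{The quasi-split case}
Let $G$ be a quasi-split form over $X$ of a group as in Section 1. Suppose it is split by a finite \'etale Galois cover $X'\to X$ whose group $\Gamma$ has order prime to $p$. The data $\la$ and $\phi_0$ are now $\Gamma$-equivariant data on $X'$, and $\kC$ is obtained by descent from $X'$. For $Y$ we take a component of the normalized cameral curve over $X'$. It is Galois over $X$, with group $W_a\subset W\rtimes\Gamma$. We define $\kt_a$, $\kn_a$ and ampleness by the same formulas.

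\begin{thm}
With these definitions, Theorem \ref{main} holds for $G$.
\end{thm}

\begin{proof}
The proof of Theorem \ref{main} uses individual roots and coweights only over the rings $\co_x$ and over $Y$, where $G$ is split. The degree of $\kC$ and the injection \eqref{colength} can be checked on $X'$. The inertia groups lie in $W$ because $X'\to X$ is \'etale, so the local calculations of Lemmas \ref{local} and \ref{fixed} are unchanged. The derivations of Section 3 kill $k(X')$, since $X'$ is defined over $k$. Finally, one replaces $|W|$ by $|W|\,|\Gamma|$, which is still prime to $p$. Of Proposition \ref{size}, only part (iv) is used, and its proof is unchanged.
\end{proof}

\subsection{Moving poles}
Let $G$ be split, semisimple and simply connected, and let $V$ be an irreducible representation of the dual group, with highest weight $\nu$. As $D$ runs over the symmetric power $X^{(d)}$, the fibrations attached to $\la=\nu D$ form a family $f_d:\cM_d\to\cA_d$. If an ample point exists, then $d\langle\omega_i,-w_0\nu\rangle>2g$ for all $i$ by \eqref{colength}. In that case $\cA_d$ is a vector bundle over $X^{(d)}$.

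Let $\tilde f:\tilde\cM\to\tilde\cA$ be the base change to $X^d$. Let $\tilde\cF$ be the pull-back to $\tilde\cM$ of the fusion product of $d$ copies of $IC_\nu$. Up to shift, $\cK_{d,V}$ is the $\mathfrak S_d$-invariant summand of the direct image of $\tilde\cF$ on $\cM_d$ \cite{FN}.

\begin{proof}[Proof of Theorem \ref{intro2}]
The fusion product is the intersection complex of the global Schubert variety over $X^d$, and it is universally locally acyclic over $X^d$ \cite{MV}. The proof of Proposition \ref{model} applies with this variety in place of $\Grb_\la$, and with $N$ a large multiple of $\sum[x_i]$. Indeed, in the lifting problem the points $x_i$ are prescribed together with $h$.

So, over an open set containing the ample points, $\tilde\cF$ is a shifted intersection complex and is universally locally acyclic over $X^d$. By properness, $\tilde f_*\tilde\cF$ is semisimple there, and each of its summands is universally locally acyclic over $X^d$. A non-zero complex with this property is non-zero on the generic fibre. Hence every support dominates $X^d$.

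Let $Z$ be the support of a simple stable summand, and suppose that it contains an ample point. The proof of Proposition \ref{size}(iv) allows the divisor to vary, so the generic point of $Z$ is ample. Restrict to the geometric generic fibre over $X^d$. There the points $x_i$ are distinct, and $\tilde\cF$ is, up to shift, the complex $\cF$ for $\la=\nu\sum[x_i]$. Theorem \ref{main}, applied over the algebraic closure of $k(X^d)$, shows that $Z$ is dense in $\tilde\cA$.

The map $\tilde\cA\to\cA_d$ is finite and surjective. Direct image along it preserves semisimplicity and full support, and commutes with the action of $\cP$. Removing the images of the excluded closed subsets and taking $\mathfrak S_d$-invariants finishes the proof.
\end{proof}

\section*{Appendix: Global classes on Schubert varieties}

The following fact is well known; compare Ginzburg \cite{Gi}. We include the argument for completeness.

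\begin{lem}\label{global}
For $\mu\leq\la$, restriction from $H^*(\cY,\cS)$ to the cohomology of the stalk of $\cS$ at a point of $\Gr_\mu$ is surjective.
\end{lem}

\begin{proof}
By the K\"unneth formula we may assume that $S$ is one point, with uniformizer $\varpi$. By spreading out we may work over a finite field, where $\cS$ is pure of weight zero. The cohomology groups $H^*(\Grb_\la,\cS)$ and $H^*(BG_N)$ are pure, and $G_N$ is connected. So the Leray spectral sequence degenerates, and $H^*(\cY,\cS)\to H^*(\Grb_\la,\cS)$ is surjective.

Let $C$ be the intersection of $\Grb_\la$ with the translate by $\varpi^\mu$ of the open cell of the affine Grassmannian. It is an open neighbourhood of $\varpi^\mu$. Loop rotation, corrected by the cocharacter $\mu$, contracts $C$ to $\varpi^\mu$ and preserves $\cS$. Hence $H^j(C,\cS)$ equals the $j$-th cohomology of the stalk. As cohomology of $C$ it has weights $\geq j$, and as a stalk it has weights $\leq j$. So it is pure of weight $j$.

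The cokernel of $H^j(\Grb_\la,\cS)\to H^j(C,\cS)$ embeds in the cohomology of degree $j+1$ with supports in $\Grb_\la-C$. That group has weights $\geq j+1$, so the cokernel is zero.
\end{proof}

\end{document}
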